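\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\PP}{\mathbb{RP}^1}
\newcommand{\one}{\mathbbm 1}
\newcommand{\mc}{\mathcal}
\newcommand{\me}{\mathrm e}
\newcommand{\mi}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spec}{\operatorname{spec}}
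\newcommand{\SL}{\mathrm{SL}(2,\R)}

\begin{document}

\title[Random substitution potentials]{Localisation and spectra\\ for random substitution potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every bounded ergodic potential on $\Z$ that is not bilaterally deterministic has a positive and continuous Lyapunov exponent outside a finite set of energies, and is almost surely dynamically localised away from this set. No independence or mixing is assumed. As an application, the Schr\"odinger operators generated by a primitive random substitution are Anderson localised if and only if the potential has positive entropy. For the random Fibonacci substitution, at every non-zero coupling, dynamical localisation holds at all energies and the spectrum is the closure of its interior.
\end{abstract}

\maketitle

\section{Introduction}

Godr\`eche and Luck \cite{GL} proposed random substitutions as models of quasicrystals in which long-range order coexists with positive entropy. Gohlke and Spindeler \cite{GS} equipped the associated subshifts with ergodic frequency measures. They named two objects for which such a measure is needed, namely the diffraction measure and the spectrum of a Schr\"odinger operator. Much is now known about diffraction and entropy \cite{BSS,GMRS}, but we are not aware of a rigorous study of the operators. The two neighbouring classes of potentials behave in opposite ways. For an aperiodic primitive substitution, the spectrum is a Cantor set of measure zero on which the Lyapunov exponent vanishes \cite{Suto,Lenz}. For independent, identically distributed potentials, it is a finite union of intervals and all eigenfunctions decay exponentially \cite{CKM}. Numerical work on Fibonacci chains with phason flips has suggested that strongly correlated disorder might be too weak to cause localisation \cite{VP}.

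Kotani theory does not decide between these pictures. It gives a positive exponent at Lebesgue almost every energy for all aperiodic potentials with finitely many values \cite{Kotani}, including the deterministic ones. Localisation at arbitrary coupling is known for independent random words \cite{DSS}, for independent values with varying distributions \cite{GK}, and for block factors of independent sequences \cite{DGK}. Avila, Damanik and Zhang \cite{ADZ1,ADZ2} proved it for locally constant functions over a shift of finite type with a fixed point and a measure of bounded distortion; see also \cite{Markov} for Markov and hidden Markov potentials. All of these models have a built-in independence or Markov-like structure. A frequency measure, in contrast, can produce Bragg peaks, and its support need not contain any periodic point.

We prove that no such structure is needed. Our only assumption on a bounded ergodic potential is that its values on some finite window are not determined by its values outside that window. Theorem~\ref{thm:main} then provides a finite set of energies outside which the Lyapunov exponent is positive and continuous. Almost surely, the spectrum is pure point, the eigenfunctions decay at the Lyapunov rate, and exponential dynamical localisation holds away from the finite set. For a primitive random substitution, the assumption turns out to be equivalent to positive entropy of the potential, which leads to a complete dichotomy (Theorem~\ref{thm:dichotomy}). We also study the spectrum as a set. If the entropy is positive, the measure of its interior tends to $4$ at weak coupling (Theorem~\ref{thm:weak}). For the random Fibonacci substitution, at every non-zero coupling, there are no exceptional energies and the spectrum is the closure of its interior (Theorem~\ref{thm:fib}). There are no periodic points in this case, so the intervals cannot be obtained as bands of periodic potentials in the hull.

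Several of our tools are borrowed. As in \cite{ADZ1,ADZ2}, the exceptional energies are those that admit an $su$-state, and we use Ledrappier's invariance principle \cite{Led,AV} and the uniqueness of the $u$-state. In place of periodic orbits, we use local modifications of a single typical sequence to show that these energies are finite in number. Large deviation estimates are not available under our assumption. We replace them by a law of large numbers for energies that are chosen as a function of the past, which adapts the martingale argument of Breiman and of Furstenberg and Kifer \cite{Breiman,FK} to a discontinuous transition kernel. Double resonances are then removed by looking at the endpoints of sets of bad energies, in the spirit of Jitomirskaya and Zhu \cite{JZ}. To find intervals in the spectrum, we construct atypical realisations with decaying solutions, an idea used by Damanik and Gorodetski \cite{DG} near the top of the spectrum of another model.

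Section~\ref{sec:setting} fixes the setting. Exceptional energies are treated in Section~\ref{sec:exceptional} and the law of large numbers in Section~\ref{sec:lln}. Both are combined in Section~\ref{sec:loc} to obtain the main result, which we apply to random substitutions in Section~\ref{sec:dichotomy}. The last two sections deal with intervals in the spectrum and with the random Fibonacci substitution.

\section{Ergodic potentials and random substitutions}\label{sec:setting}

Let $K\subset\R$ be compact, let $S$ be the left shift on $\Omega=K^{\Z}$, and let $\mu$ be an ergodic probability measure on $\Omega$. For an interval $W\subset\Z$, we write $x_W$ for the corresponding subword of $x$. Each $x\in\Omega$ defines an operator on $\ell^2(\Z)$,
\[
(H_x\psi)(n)\,=\,\psi(n+1)+\psi(n-1)+x_n\psi(n).
\]
The transfer matrices of a real number $t$ and of a real word $w=w_1\cdots w_r$ are
\[
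A_E(t)\,=\,\begin{pmatrix}E-t&-1\\1&0\end{pmatrix},\qquad A_E(w)\,=\,A_E(w_r)\cdots A_E(w_1).
\]
We often omit the index $E$. By a \emph{solution}, we mean a real sequence $\psi$ with $H_x\psi=E\psi$. The vectors $\Psi(n)=(\psi(n),\psi(n-1))^{\intercal}$ then satisfy $\Psi(n)=A_E(x_{[m,n)})\Psi(m)$ for $m<n$. Matrices carry the Hilbert--Schmidt norm, so that $\|A^{-1}\|=\|A\|$ on $\SL$. The Lyapunov exponent is
\[
L(E)\,=\,\lim_{n\to\infty}\frac1n\int\log\|A_E(x_{[0,n)})\|\dd\mu(x).
\]

We use the following standard facts \cite{DF}. There is a compact set $\Sigma$ such that $\spec(H_x)=\Sigma$ almost surely and $\spec(H_x)\subset\Sigma$ for all $x\in\supp\mu$. A fixed energy is almost surely not an eigenvalue. By Schnol's theorem, the energies with a non-zero polynomially bounded solution lie in $\spec(H_x)$ and carry all spectral measures of $H_x$. By the theorem of Craig and Simon \cite{CS}, almost every $x$ satisfies
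\begin{equation}\label{eq:CS}
\limsup_{n\to\infty}\frac1n\log\max\bigl\{\|A_E(x_{[0,n)})\|,\|A_E(x_{[-n,0)})\|\bigr\}\,\leqslant\,L(E)\quad\text{for all }E\in\R .
\end{equation}

\begin{definition}[compare \cite{OW}]
The measure $\mu$ is \emph{bilaterally deterministic} if, for every $r\in\N$, the word $x_{[0,r)}$ agrees almost surely with a measurable function of $(x_j)_{j\notin[0,r)}$.
\end{definition}

\begin{example}
The sum of a non-constant i.i.d.\ sequence and an independent ergodic sequence is not bilaterally deterministic. Neither is an irreducible Markov chain of positive entropy on a finite subset of $\R$, since it has two different paths with the same length and the same endpoints. If $K$ is finite and $\mu$ has zero entropy, the past determines the future, so $\mu$ is bilaterally deterministic.
\end{example}

A \emph{random substitution} $\vartheta$ on a finite alphabet $\mc A$ assigns to each letter a finitely supported probability distribution on the non-empty words. It acts on words and sequences by replacing all letters independently. An outcome of $\vartheta^k(w)$ that has positive probability is a \emph{realisation}. The subwords of realisations of $\vartheta^k(a)$, with $k\in\N$ and $a\in\mc A$, are called \emph{legal}, and $\X_\vartheta$ is the set of sequences in $\mc A^\Z$ all of whose subwords are legal. If $y\in\X_\vartheta$ and each $y_i$ is replaced by any realisation of $\vartheta^k(y_i)$, the result is again in $\X_\vartheta$. Throughout, $\vartheta$ is \emph{primitive} and \emph{expanding}. This means that the matrix of expected letter counts is primitive, with Perron--Frobenius eigenvalue $\lambda>1$.

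We need three properties of the \emph{frequency measure} $\mu_\vartheta$ on $\X_\vartheta$, taken from \cite[Prop.~4.3, Prop.~5.3 and Thm.~5.9]{GS}.
\begin{itemize}
\item[(F1)] The measure $\mu_\vartheta$ is ergodic, and the cylinder $[w]$ of each legal word has positive measure.
\item[(F2)] The frequency of $w$ in $\vartheta^n(a)$ converges almost surely to $\mu_\vartheta[w]$. In particular, given finitely many legal words, for all large $n$ and all $a$ some realisation of $\vartheta^n(a)$ contains all of them.
\item[(F3)] If $\vartheta^k(y)$ is positioned so that the image of $y_0$ starts at the origin, then
\[
\mu_\vartheta\,=\,\lambda^{-k}\int\mathbb E\sum_{0\leqslant j<|\vartheta^k(y_0)|}\delta_{S^j\vartheta^k(y)}\dd\mu_\vartheta(y).
\]
\end{itemize}
On cylinders that start at the origin, (F3) is the eigenvector equation by which $\mu_\vartheta$ is defined in \cite{GS}. It extends to all Borel sets because both sides are shift-invariant.

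Given a map $f\colon\mc A\to\R$, applied letter by letter, we obtain the ergodic potential $\mu=f_*\mu_\vartheta$, with support $f(\X_\vartheta)$. We do not require $f$ to be injective.

\section{Exceptional energies}\label{sec:exceptional}

We identify the line through $(1,\xi)^{\intercal}$ with $\xi\in\PP=\R\cup\{\infty\}$. Then
\[
A_E(t)\xi\,=\,\frac1{E-t-\xi},\qquad A_E(t)^{-1}\eta\,=\,E-t-\frac1\eta .
\]
Matrices act on measures by push-forward. Let $\mc F^-$ and $\mc F^+$ be the $\sigma$-algebras generated by $(x_j)_{j<0}$ and by $(x_j)_{j\geqslant0}$, completed with respect to $\mu$.

\begin{definition}
An \emph{invariant family} at $E$ is a measurable family $(m_x)_{x\in\Omega}$ of probability measures on $\PP$ such that $A_E(x_0)m_x=m_{Sx}$ almost surely. The energy $E$ is \emph{exceptional} if some invariant family is both $\mc F^-$-measurable and $\mc F^+$-measurable. The set of exceptional energies is denoted by $\mc E$.
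\end{definition}

Invariant families are the disintegrations of those invariant measures of the projective skew product that project to $\mu$. They exist by compactness. Ledrappier's theorem, in the form given in \cite[Thm.~A]{AV}, says the following. If the Lyapunov exponent vanishes, and the base map and the cocycle are measurable with respect to a generating $\sigma$-algebra, then so is every invariant family. If $L(E)>0$, we have instead the two Oseledets directions $\xi^u(x)\neq\xi^s(x)$, which are measurable with respect to $\mc F^-$ and $\mc F^+$, respectively.

\begin{lemma}\label{lem:unique}
If $E\notin\mc E$, then $L(E)>0$, and $\delta_{\xi^u}$ is the only $\mc F^-$-measurable invariant family.
\end{lemma}

\begin{proof}
Suppose $L(E)=0$. We apply Ledrappier's theorem to the cocycle, with $\mc F^+$, and to its inverse, with $\mc F^-$. This shows that $E\in\mc E$.

If $L(E)>0$, every invariant family has the form $\alpha\delta_{\xi^u}+(1-\alpha)\delta_{\xi^s}$ with a constant $\alpha$; see \cite[Ch.~5]{Viana}. If such a family is $\mc F^-$-measurable and $\alpha<1$, then $\delta_{\xi^s}$ is $\mc F^-$-measurable as well, and hence $E\in\mc E$.
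\end{proof}

The finiteness of $\mc E$ will be reduced to an algebraic statement. We call $(u,v)$ a \emph{reduced pair} if $u$ and $v$ are real words of the same length $r\geqslant3$ with $u_1\neq v_1$ and $u_r\neq v_r$.

\begin{lemma}\label{lem:algebra}
Let $(u,v)$ and $(u',v')$ be reduced pairs and let $z$ be a real word. There are only finitely many $E\in\R$ for which the matrices
\[
G\,=\,A(v)^{-1}A(u)\quad\text{and}\quad G'\,=\,A(uz)^{-1}A(v')^{-1}A(u')A(uz)
\]
preserve a common probability measure on $\PP$.
\end{lemma}

\begin{proof}
The stabiliser in $\SL$ of a probability measure on $\PP$ is either conjugate to a group of rotations or preserves a set of one or two points \cite[Ch.~6]{Viana}. In both cases, the squares of any two of its elements have a common eigenvector in $\C^2$. For $G^2$ and $G'^2$, this is equivalent to the trace of their commutator being $2$. The trace is a polynomial in $E$. It therefore suffices to show that, for large $E$, the M\"obius maps $G^2$ and $G'^2$ have no common fixed point on the Riemann sphere.

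Let $\mathbb D$ be the closed unit disc. For large $E$, each of the finitely many maps $A(t)$ involved sends $\mathbb D$ into $\mathbb D$. For a word $w$ of length $r\geqslant2$, we have
\begin{equation}\label{eq:asymp}
\frac1{A(w)\xi}\,=\,E-w_r+O(E^{-1}),\qquad A(w)^{-1}\eta\,=\,E-w_1+O(E^{-1}),
\end{equation}
uniformly in $\xi\in\mathbb D$ and $\eta\notin\mathbb D$. For a reduced pair and large $E$, an equality $A(u)\xi=A(v)\xi=\eta$ thus forces $\xi\notin\mathbb D$ and $\eta\in\mathbb D$. If $G$ fixes $\xi$, it follows that $A(uz)\xi\in\mathbb D$. The same observation for $(u',v')$ shows that $G'$ does not fix $\xi$.

It remains to see that $G^2$ is not the identity map, and likewise for $G'$, since passing to the square then creates no new fixed points. By \eqref{eq:asymp}, we have $A(v_r)^{-1}A(u)\,0=u_r-v_r+O(E^{-1})$, which is bounded away from zero. Applying $A(v_{r-1})^{-1}$ gives $E+O(1)$, and the remaining $r-2\geqslant1$ steps give $G\,0=E-v_1+O(E^{-1})$. By symmetry, $G^{-1}0=E-u_1+O(E^{-1})$. Hence $G\neq G^{-1}$ as maps. The matrix $G'$ is conjugate to one of the same form.
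\end{proof}

\begin{prop}\label{prop:finite}
If $\mu$ is not bilaterally deterministic, then $\mc E$ is finite.
\end{prop}

\begin{proof}
Let $\rho_x$ be the conditional distribution of $x_{[0,r)}$ given all other coordinates. For a suitable $r$, the set
\[
B\,=\,\{x\in\Omega:\supp\rho_x\text{ contains a word other than }x_{[0,r)}\}
\]
has positive measure. Let $E\in\mc E$, and let $m$ be a family as in the definition of $\mc E$. Draw $x$ from $\mu$, and form $x'$ by resampling $x_{[0,r)}$ from $\rho_x$. Then $x'$ has distribution $\mu$ and agrees with $x$ outside $[0,r)$. Hence $m_{x'}=m_x$ and $m_{S^rx'}=m_{S^rx}$ almost surely. By invariance, and by continuity in $w$, almost every $x$ satisfies
\begin{equation}\label{eq:resample}
A_E(w)\,m_x\,=\,m_{S^rx}\quad\text{for all }w\in\supp\rho_x .
\end{equation}

Suppose that $\mc E$ has a countably infinite subset $\mc E_0$. Choose $x$ such that \eqref{eq:resample} and the invariance relation hold along its whole orbit, for all $E\in\mc E_0$, and such that $S^nx\in B$ for infinitely many $n>0$. Take four such times with $n_{j+1}>n_j+r$. For each $j$, replace the subword of $x$ on $[n_j,n_j+r)$ by a different word from $\supp\rho_{S^{n_j}x}$.

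Let $[i,i')$ be the smallest interval that contains all letters changed in the first two windows. Let $u$ and $v$ be the words on $[i,i')$ before and after the change. They form a reduced pair. By \eqref{eq:resample} and invariance, both $A(u)$ and $A(v)$ map $m_{S^ix}$ to $m_{S^{i'}x}$. The last two windows give a reduced pair $(u',v')$ in the same way. If $z$ is the subword of $x$ between $u$ and $u'$, then $G$ and $G'$ preserve $m_{S^ix}$ for every $E\in\mc E_0$. The five words do not depend on $E$, so this contradicts Lemma~\ref{lem:algebra}.
\end{proof}

\section{Transfer matrices at predictable energies}\label{sec:lln}

In this section and the next, $\mu$ is not bilaterally deterministic. We show that transfer matrices grow at the Lyapunov rate even if the energy is chosen after inspecting one side of the potential.

Let $\Omega^-$ be the compact space of pasts $p=(\ldots,p_{-2},p_{-1})$. Put $\pi_j(x)=(\ldots,x_{j-2},x_{j-1})$, and let $\mu^-$ be the distribution of $\pi_0(x)$. Let $g(p,\cdot)$ be the conditional distribution of $x_0$ given $\pi_0(x)=p$. On $Z=\Omega^-\times\PP$, we define a Markov operator by
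\[
(P_E\phi)(p,\xi)\,=\,\int\phi\bigl(pt,A_E(t)\xi\bigr)\,g(p,\mathrm dt),
\]
where $pt$ is the past $p$ with $t$ appended. The map $p\mapsto g(p,\cdot)$ need not be continuous. By Lusin's theorem, we can fix compact sets $C_l\subset\Omega^-$, with $\mu^-(C_l)>1-1/l$, on which it is weakly continuous. We also put
\[
\Phi_E(p,\xi)\,=\,-\log\|A_E(p_{-1})^{-1}e\|,
\]
where $e$ is a unit vector in the direction $\xi$. This function is jointly continuous in $(E,p,\xi)$.

\begin{lemma}\label{lem:stable}
Let $E_k\to E\notin\mc E$, and let $\nu_k$ be probability measures on $Z$ with the following properties.
\begin{itemize}
\item[(a)] Their marginals on $\Omega^-$ converge weakly to $\mu^-$, and $\nu_k(C_l\times\PP)\to\mu^-(C_l)$ for each $l$.
\item[(b)] We have $\int(\phi-P_{E_k}\phi)\dd\nu_k\to0$ for all $\phi$ in a dense subset of $C(Z)$.
\end{itemize}
Then $\int\Phi_{E_k}\dd\nu_k\to L(E)$.
\end{lemma}

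\begin{proof}
We may assume that $\nu_k$ converges weakly to some $\nu$, which has marginal $\mu^-$. Take $\phi$ as in (b). The function $(E',p,\xi)\mapsto P_{E'}\phi(p,\xi)$ is continuous on $\R\times C_l\times\PP$. By Tietze's theorem, its restriction to this set has a continuous extension to $\R\times Z$ that is bounded by $\|\phi\|_\infty$. Comparing with this extension and using (a), we find
\[
\limsup_{k\to\infty}\Bigl|\int P_{E_k}\phi\dd\nu_k-\int P_E\phi\dd\nu\Bigr|\,\leqslant\,\frac{4\|\phi\|_\infty}{l}.
\]
Since $l$ is arbitrary, (b) shows that $\nu$ is stationary for $P_E$.

Let $(\nu_p)$ be the disintegration of $\nu$ over $\Omega^-$. The map $(p,t)\mapsto pt$ is a bijection that sends $\mu^-(\mathrm dp)\,g(p,\mathrm dt)$ to $\mu^-$. By stationarity and the uniqueness of disintegrations, $\nu_{pt}=A_E(t)\nu_p$ almost surely. Thus $x\mapsto\nu_{\pi_0(x)}$ is an $\mc F^-$-measurable invariant family, which equals $\delta_{\xi^u}$ by Lemma~\ref{lem:unique}. Vectors in the direction $\xi^u$ grow at the rate $L(E)$, so $\int\Phi_E\dd\nu=L(E)$ by the ergodic theorem.
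\end{proof}

\begin{prop}\label{prop:cont}
The function $L$ is positive and continuous on $\R\setminus\mc E$.
\end{prop}

\begin{proof}
Positivity is part of Lemma~\ref{lem:unique}. Let $E_k\to E$ in $\R\setminus\mc E$, and let $\nu_k$ be the distribution of $(\pi_0(x),\xi^u(x))$ at the energy $E_k$. It has marginal $\mu^-$, is stationary for $P_{E_k}$, and satisfies $\int\Phi_{E_k}\dd\nu_k=L(E_k)$. Now apply Lemma~\ref{lem:stable}.
\end{proof}

We call a measurable function $E\colon\Omega\to\R$ \emph{predictable} for an interval $W\subset\Z$ if it depends only on the coordinates to the left of $W$, or only on those to the right of $W$.

\begin{prop}\label{prop:lln}
Let $I\subset\R\setminus\mc E$ be a compact interval and let $\tau>0$. For each $N$, let $\mc P_N$ be a family of pairs $(W,E)$, where $W\subset[-2N,2N]$ is a non-random interval with $|W|\geqslant\tau N$ and $E\colon\Omega\to I$ is predictable for $W$. If the cardinality of $\mc P_N$ grows at most polynomially, then almost surely
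\[
\lim_{N\to\infty}\ \max_{(W,E)\in\mc P_N}\Bigl|\frac1{|W|}\log\|A_{E(x)}(x_W)\|-L(E(x))\Bigr|\,=\,0 .
\]
\end{prop}

\begin{proof}
The matrix $A(t)^{-1}$ is obtained from $A(t)$ by exchanging the two coordinates. Hence the reflection $x_j\mapsto x_{-1-j}$ changes neither $L$ nor $\mc E$, and reversing a word does not change the norm of its transfer matrix. We may therefore assume that each $E$ depends on the coordinates to the left of $W$. It also suffices to prove the claim with $\|A_{E(x)}(x_W)e\|$ in place of the matrix norm, for each standard basis vector $e$. Let $\xi$ be the direction of $e$.

For $W=[n,n+R)$ and $n\leqslant j\leqslant n+R$, put $z_j=\bigl(\pi_j(x),A_{E(x)}(x_{[n,j)})\xi\bigr)\in Z$. Both $z_j$ and $E(x)$ are functions of $(x_i)_{i<j}$. For $\phi\in C(Z)$, the terms of
\begin{equation}\label{eq:mart}
\frac1R\sum_{j=n}^{n+R-1}\bigl(\phi(z_{j+1})-P_{E(x)}\phi(z_j)\bigr)
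\end{equation}
are thus bounded martingale differences. By the Azuma--Hoeffding inequality, the modulus of \eqref{eq:mart} exceeds $\eta>0$ with probability at most $2\exp(-R\eta^2/(8\|\phi\|_\infty^2))$. By the Borel--Cantelli lemma, \eqref{eq:mart} almost surely tends to zero, uniformly over $\mc P_N$, for all $\phi$ in a countable dense subset of $C(Z)$.

Next, let $h$ range over a countable dense subset of $C(\Omega^-)$ and over the indicator functions of the sets $C_l$. A sum over $W$ is a sum or difference of two ergodic sums that start at the origin and have length $O(N)$. Since $|W|\geqslant\tau N$, the averages of $h(\pi_j(x))$ over $j\in W$ almost surely converge to $\int h\dd\mu^-$, uniformly over $\mc P_N$.

Fix $x$ with these two properties. Take any sequence of pairs from $\mc P_{N_k}$, with $N_k\to\infty$, whose energies at $x$ converge, say $E_k\to E\in I$. The empirical measures $\nu_k=R^{-1}\sum_{j=n+1}^{n+R}\delta_{z_j}$ satisfy the assumptions of Lemma~\ref{lem:stable}. Hence
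\[
\frac1R\log\|A_{E_k}(x_W)e\|\,=\,\int\Phi_{E_k}\dd\nu_k\,\longrightarrow\,L(E)\,=\,\lim_{k\to\infty}L(E_k).
\]
The claim follows by the compactness of $I$.
\end{proof}

\section{Localisation}\label{sec:loc}

The last proposition controls polynomially many energies at a time. The next one passes to all energies.

\begin{prop}\label{prop:decay}
Almost every $x$ has the following property. For every compact set $I\subset\R\setminus\mc E$, every $0<\gamma<\min_IL$ and every $\delta>0$, there is a constant $C$ such that
\begin{equation}\label{eq:decay}
\|\Psi(n)\|\,\|\Psi(m)\|\,\leqslant\,C\,\me^{\delta N-\gamma|n-m|}\max_{|j|\leqslant6N}\|\Psi(j)\|^2
\end{equation}
for all $N\in\N$, all $|n|,|m|\leqslant N$, and all solutions with energy in $I$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:cont} and a covering argument, we may assume that $I$ is an interval on which $|L-L_0|<\eps$, where $L_0-7\eps>\gamma$. Countably many choices of the parameters suffice, so we regard them as fixed. Fix $\tau\in(0,1)$ and put $R=\lceil\tau N\rceil$.

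For $|n|\leqslant N$, write $A^+=A_E(x_{[n,n+R)})$ and $A^-=A_E(x_{[n-R,n)})$. Let $B(n)$ be the closed set of those $E\in I$ for which
\[
\|A^+A^-\|\leqslant\me^{2R(L_0-2\eps)}\quad\text{or}\quad\|A^+\|\geqslant\me^{R(L_0+2\eps)}\quad\text{or}\quad\|A^-\|\geqslant\me^{R(L_0+2\eps)} .
\]
The squares of these norms are polynomials in $E$ of degrees $4R$, $2R$ and $2R$. Consider the endpoints of $I$ and the points of $I$ where equality holds in one of the three conditions. We list them in increasing order as $b_1(n),\ldots,b_{8R+2}(n)$, repeating the last one if necessary. They are measurable functions of $x_{[n-R,n+R)}$, and they include all boundary points of $B(n)$.

If $|n-n'|\geqslant2R$, each $b_i(n)$ is predictable for the three intervals that occur in the definition of $B(n')$. There are $O(N^3)$ triples $(i,n,n')$. By Proposition~\ref{prop:lln}, almost surely and for all large $N$, we have $b_i(n)\notin B(n')$ for all such triples. If $B(n)$ and $B(n')$ intersected, the smallest point of the intersection would be a boundary point of one of them. Hence
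\begin{equation}\label{eq:nores}
B(n)\cap B(n')\,=\,\varnothing\quad\text{whenever }|n|,|n'|\leqslant N\text{ and }|n-n'|\geqslant2R .
\end{equation}

Now let $\psi$ be a non-zero solution with energy $E\in I$. Put $e=\Psi(n)/\|\Psi(n)\|$, and let $e_\perp$ be a unit vector orthogonal to $e$. We have $\|e_\perp^{\intercal}A^-\|=\|(A^-)^{-1}e\|$ because $\det A^-=1$. Inserting $\one=ee^{\intercal}+e_\perp e_\perp^{\intercal}$ between $A^+$ and $A^-$ gives
\[
\|A^+A^-\|\,\|\Psi(n)\|\,\leqslant\,\|A^-\|\,\|\Psi(n+R)\|+\|A^+\|\,\|\Psi(n-R)\| .
\]
If $E\notin B(n)$ and $N$ is large, it follows that
\begin{equation}\label{eq:regular}
\|\Psi(n)\|\,\leqslant\,2\me^{-R(L_0-6\eps)}\max_\pm\|\Psi(n\pm R)\|\,\leqslant\,\me^{-\gamma R}\max_\pm\|\Psi(n\pm R)\| .
\end{equation}

By \eqref{eq:nores}, there is a site $c=c(E,N)$ such that \eqref{eq:regular} holds for all $|n|\leqslant N$ with $|n-c|\geqslant2R$. Put $d(n)=\min\{|n-c|,N-|n|\}$. Starting from $n$, we can iterate \eqref{eq:regular} at least $d(n)/R-3$ times, and obtain
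\[
\|\Psi(n)\|\,\leqslant\,\me^{-\gamma(d(n)-3R)}\max_{|j|\leqslant2N}\|\Psi(j)\| .
\]
If $|n|,|m|\leqslant N/3$, then $d(n)+d(m)\geqslant|n-m|$. Multiplying the bounds for $n$ and $m$, replacing $N$ by $3N$, and choosing $18\gamma\tau<\delta$, we obtain \eqref{eq:decay} for large $N$. The finitely many remaining values of $N$ are absorbed in $C$.
\end{proof}

This brings us to the main result.

\begin{theorem}\label{thm:main}
Let $\mu$ be a bounded ergodic potential that is not bilaterally deterministic. Then $\mc E$ is finite, and $L$ is positive and continuous on $\R\setminus\mc E$. Moreover, the following statements hold for $\mu$-almost every $x$.
\begin{itemize}
\item[(a)] The operator $H_x$ has pure point spectrum, and every eigenfunction, with eigenvalue $E$, satisfies
\[
\lim_{|n|\to\infty}\frac1{|n|}\log\|\Psi(n)\|\,=\,-L(E)\,<\,0 .
\]
\item[(b)] For every compact set $I\subset\R\setminus\mc E$, every $0<\gamma<\min_IL$ and every $\delta>0$, there is a constant $C$ such that, for all $n,m\in\Z$,
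\[
\sup_{t\in\R}\bigl|\langle\delta_n,\me^{-\mi tH_x}1_I(H_x)\delta_m\rangle\bigr|\,\leqslant\,C\,\me^{\delta|m|}\,\me^{-\gamma|n-m|}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
The first assertions are Propositions~\ref{prop:finite} and~\ref{prop:cont}. Take $x$ that satisfies \eqref{eq:CS} and Proposition~\ref{prop:decay}, and such that no point of the finite set $\mc E$ is an eigenvalue of $H_x$.

Let $\psi$ be a non-zero polynomially bounded solution with energy $E\notin\mc E$. Applying \eqref{eq:decay} with $I=\{E\}$, $m=0$ and $N=|n|$ gives $\limsup|n|^{-1}\log\|\Psi(n)\|\leqslant-L(E)$. The matching lower bound follows from \eqref{eq:CS}. In particular, $E$ is an eigenvalue. By Schnol's theorem, the spectral measures are carried by a countable set, which proves (a).

Let $(\psi_k)$ be the real normalised eigenfunctions with eigenvalues in $I$. We have $\sum_k\|\Psi_k(j)\|^2\leqslant2$ for each $j$. Bounding the maximum in \eqref{eq:decay} by a sum, we get
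\[
\sum_k|\psi_k(n)\psi_k(m)|\,\leqslant\,2C(12N+1)\,\me^{\delta N-\gamma|n-m|},\qquad N=1+|m|+|n-m| .
\]
The left-hand side dominates the supremum in (b). Since $\gamma<\min_IL$ and $\delta>0$ are arbitrary, (b) follows.
\end{proof}

\begin{remark}
The set $\mc E$ cannot be dispensed with. The random substitution that maps both $a$ and $b$ to $aa$ or $bb$, with equal probabilities, generates the random dimer model. If $0<|f(a)-f(b)|<2$, then $L$ vanishes at $f(a)$ and $f(b)$, and wave packets spread superdiffusively \cite{JSS}.
\end{remark}

\section{A dichotomy for random substitutions}\label{sec:dichotomy}

Let $\mu=f_*\mu_\vartheta$ be as in Section~\ref{sec:setting}. We first describe bilateral determinism in combinatorial terms.

\begin{definition}
A \emph{switch} is a pair $u,v$ of realisations of $\vartheta^k(w)$, for some $k\in\N$ and some legal word $w$, such that $|u|=|v|$ and $f(u)\neq f(v)$.
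\end{definition}

\begin{lemma}\label{lem:switch}
Let $w$ be legal and let $k\in\N$. There is a random pair $(x^-,x^+)$ of one-sided sequences such that, for every realisation $u$ of $\vartheta^k(w)$, the distribution of $x^-.ux^+$ is absolutely continuous with respect to $\mu_\vartheta$. Here, the dot precedes the origin. In particular, if there is a switch, then $\mu$ is not bilaterally deterministic.
\end{lemma}

\begin{proof}
Keeping only the term $j=0$ in (F3), we see that the distribution of $\vartheta^k(y)$, with $y$ drawn from $\mu_\vartheta$, is at most $\lambda^k\mu_\vartheta$. Condition on the event $y\in[w]$, which has positive probability. Then $\vartheta^k(y)=x^-.\vartheta^k(w)x^+$, and the middle word is independent of $(x^-,x^+)$. Conditioning further on its value proves the first claim.

Let $u,v$ be a switch of length $r$. If the potential on $[0,r)$ were almost surely a function of the other coordinates, this function would take both values $f(u)$ and $f(v)$ at almost every $(f(x^-),f(x^+))$, which is impossible.
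\end{proof}

\begin{lemma}\label{lem:noswitch}
If there is no switch, then $f(\X_\vartheta)$ is a periodic orbit, or it equals $f(\X_\varrho)$ for a primitive deterministic substitution $\varrho$.
\end{lemma}

\begin{proof}
Suppose first that some $\vartheta^k(a)$ has realisations $u$ and $v$ with $d=|v|-|u|>0$. Let $z$ be legal. By (F3), it occurs in a realisation of $\vartheta^k(w_0)$ for some legal word $w_0$. By (F1), there is a legal word $awa$ such that $w$ contains $w_0$. Choose a realisation $z'$ of $\vartheta^k(w)$ that contains $z$. Then $uz'v$ and $vz'u$ are realisations of $\vartheta^k(awa)$ of the same length, so they have the same image under $f$. This image contains $f(z')$ at two positions that differ by $d$. Thus $f(z')$, and hence $f(z)$, has period $d$. The subshift $f(\X_\vartheta)$ is therefore finite. As the support of an ergodic measure, it is a single orbit.

Otherwise, for all $k$ and $a$, the realisations of $\vartheta^k(a)$ have the same length, and hence the same image under $f$. By (F2), we can choose $k$ and realisations $\varrho(a)$ of $\vartheta^k(a)$ that have length at least two and contain every letter. Then $\varrho$ is primitive and $\X_\varrho\subset\X_\vartheta$. Again by (F2), each legal word $z$ occurs in a realisation of $\vartheta^{kn}(a)$ for large $n$. Hence $f(z)$ occurs in $f(\varrho^n(a))$, which gives $f(\X_\vartheta)=f(\X_\varrho)$.
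\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $\vartheta$ be an expanding primitive random substitution, let $f\colon\mc A\to\R$ be arbitrary, and let $\mu=f_*\mu_\vartheta$.
\begin{itemize}
\item[(a)] If $\mu$ has positive entropy, then there is a switch, and all conclusions of Theorem~\ref{thm:main} hold.
\item[(b)] If $\mu$ has zero entropy, then $\Sigma=\{E:L(E)=0\}$, and no $H_x$ with $x\in\supp\mu$ has an exponentially decaying eigenfunction. Unless the potential is periodic, $\Sigma$ is a Cantor set of Lebesgue measure zero.
\end{itemize}
\end{theorem}

\begin{proof}
If there is a switch, $\mu$ is not bilaterally deterministic by Lemma~\ref{lem:switch}. It then has positive entropy, and Theorem~\ref{thm:main} applies.

If there is no switch, Lemma~\ref{lem:noswitch} shows that $\supp\mu$ is a linearly recurrent subshift, so $\mu$ has zero entropy. For such subshifts, Lenz \cite{Lenz} proved that $n^{-1}\log\|A_E(x_{[0,n)})\|$ converges to $L(E)$ uniformly in $x$ for every $E$, that $\Sigma=\{L=0\}$, and that $\Sigma$ is a Cantor set of measure zero in the aperiodic case. An exponentially decaying eigenfunction would force exponential growth of the transfer matrices at an energy in $\Sigma$, so none exists.
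\end{proof}

\section{Intervals in the spectrum}\label{sec:intervals}

If $\X_\vartheta$ contains a periodic point, then the periodic points are dense \cite{RS}, and $\Sigma$ is the closure of a union of bands. In general, we have to find intervals by other means. We will use the freedom to choose realisations in order to steer a solution.

\begin{lemma}\label{lem:criterion}
Let $x\in\supp\mu$ and $E\in\R$. Suppose that, for each $e\in\R^2$, there is an $x'\in\supp\mu$ with the same past as $x$ such that $A_E(x'_{[0,n)})e$ is bounded in $n$. Then $E\in\Sigma$.
\end{lemma}

\begin{proof}
If $E\notin\Sigma$, there is a non-zero solution for $x$ that is square-summable at $-\infty$. Taking $e=\Psi(0)$ gives a bounded non-zero solution for $x'$. Hence $E\in\spec(H_{x'})\subset\Sigma$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:steer}
For each $C\geqslant1$, there is an $\eta>0$ such that, for each $N\in\N$, the following holds with some $\eps_0=\eps_0(C,N)>0$. Let $Y$, $X_i$ and $D_i$, for $i\geqslant0$, be real $2\times2$ matrices of norm at most $C$. Let $Q$ be symmetric with $C^{-1}\one\leqslant Q\leqslant C\one$ and $\langle Qp,Yp\rangle=0$ for all $p\in\R^2$. Assume that
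\begin{itemize}
\item[(a)] the numbers $a_m=\bigl\|Y-\frac1N\sum_{i=m}^{m+N-1}X_i\bigr\|$ satisfy $\limsup_n\frac1n\sum_{m<n}a_m\leqslant\eta$;
\item[(b)] $\frac1N\sum_{i=m}^{m+N-1}|\langle q,D_ip\rangle|\geqslant C^{-1}\|p\|\,\|q\|$ for all $m\geqslant0$ and $p,q\in\R^2$.
\end{itemize}
Let $0<|\eps|<\eps_0$, and let $G_i^\pm$ be matrices with $\|G_i^\pm-\one-\eps(X_i\pm D_i)\|\leqslant C\eps^2$. Then, for every $p_0\in\R^2$, the signs in the recursion $p_{i+1}=G_i^\pm p_i$ can be chosen so that $p_i\to0$.
\end{lemma}

\begin{proof}
All implied constants depend only on $C$. Let $p_0\neq0$, and put $\ell_i=\log\langle Qp_i,p_i\rangle$ and $\hat p_i=\me^{-\ell_i/2}p_i$. Then $\|\hat p_{i+1}-\hat p_i\|=O(\eps)$ and
\[
\ell_{i+1}-\ell_i\,=\,2\eps\langle Q\hat p_i,(X_i-Y)\hat p_i\rangle\pm2\eps\langle Q\hat p_i,D_i\hat p_i\rangle+O(\eps^2).
\]
We choose the sign that makes the second term non-positive. Sum over $m\leqslant i<m+N$ and replace each $\hat p_i$ by $\hat p_m$. Since $1\leqslant\|Q\hat p_m\|\,\|\hat p_m\|\leqslant C^2$, this gives
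\[
\ell_{m+N}-\ell_m\,\leqslant\,2|\eps|N\bigl(C^2a_m-C^{-1}\bigr)+O(N^2\eps^2).
\]
Take $\eta=1/(2C^3)$ and average over $m<n$. As $\ell_i$ has bounded increments, we obtain $\limsup_n\ell_n/n\leqslant-|\eps|/C+O(N\eps^2)$. This is negative for small $\eps\neq0$.
\end{proof}

Two elementary computations will be used to apply this lemma. Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $e_1=(1,0)^{\intercal}$. Increasing the entry $E-t$ by $s$ multiplies $A_E(t)$ from the right by $\one+sJe_1e_1^{\intercal}$. Also, $M^{-1}J=JM^{\intercal}$ for $M\in\SL$. If the entries $E-w_j$ are increased by $s_j=O(\eps)$, the matrix $A_E(w)$ therefore becomes
\begin{equation}\label{eq:first}
A_E(w)\Bigl(\one+J\sum_js_j\,r_jr_j^{\intercal}+O(\eps^2)\Bigr),\qquad r_j=A_E(w_1\cdots w_{j-1})^{\intercal}e_1 .
\end{equation}
After a conjugation in $\SL$, the same formula holds with another non-zero vector in place of $e_1$.

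Next, we identify the traceless symmetric matrices with $\C$, in such a way that $D\mapsto O^{\intercal}DO$ is multiplication by $\me^{2\mi\theta}$ when $O$ is the rotation by $\theta$. For such $D$, we have $\sqrt2\,\langle q,O^{\intercal}DOp\rangle=\|D\|\,\|p\|\,\|q\|\cos(2\theta+\theta_0)$, with $\theta_0$ independent of $\theta$. Since $|\cos t|+|\cos(t+s)|\geqslant|\sin s|$, rotations $O$ and $O'$ by $\theta$ and $\theta'$ satisfy
\begin{equation}\label{eq:twoangles}
|\langle q,O^{\intercal}DOp\rangle|+|\langle q,O'^{\intercal}DO'p\rangle|\,\geqslant\,\tfrac1{\sqrt2}\,|\sin2(\theta-\theta')|\,\|D\|\,\|p\|\,\|q\| .
\end{equation}

\begin{theorem}\label{thm:weak}
Suppose that $f_*\mu_\vartheta$ has positive entropy, and let $\Sigma_\kappa$ be the almost sure spectrum for the map $\kappa f$. Then the Lebesgue measure of the interior of $\Sigma_\kappa$ tends to $4$ as $\kappa\to0$.
\end{theorem}

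\begin{proof}
The upper bound follows from $\|H_x\|\leqslant2+O(\kappa)$. For the lower bound, take a switch $u,v$ for $\vartheta^k(w)$. By (F2), there is a primitive substitution $\varrho$ such that the words $\varrho(a)$ are realisations of a common power of $\vartheta$ and contain $w$. Mark one occurrence of $w$ in each $\varrho(a)$, and fix realisations of $\vartheta^k$ for all other letters. In this way, each letter $a$ is assigned two \emph{blocks} of equal length, which differ by the exchange of $u$ and $v$. If each letter of $y\in\X_\varrho$ is replaced by either of its blocks, the result lies in $\X_\vartheta$. Let the $i$th block occupy $[n_i,n_{i+1})$, with $n_0=0$, and let its word $u$ or $v$ start at $m_i$. Let $V_j$ be the mean of the two possible values of $f$ at the site $j$.

Let $E=2\cos\theta$ with $0<\theta<\pi$. We conjugate $A_E(0)$ to the rotation by $\theta$, continuously in $\theta$, and undo this rotation after every site. By \eqref{eq:first}, the two choices for the $i$th block then act as $\one+\kappa(X_i\pm D_i)+O(\kappa^2)$, where
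\[
X_i\,=\,\Bigl(\alpha\sum_{n_i\leqslant j<n_{i+1}}V_j\Bigr)J+\zeta\sum_{n_i\leqslant j<n_{i+1}}V_j\,\me^{2\mi j\theta},\qquad D_i\,=\,\zeta\,\me^{2\mi m_i\theta}\,T(\theta).
\]
Here, complex numbers stand for traceless symmetric matrices, $\alpha\in\R$ and $\zeta\in\C\setminus\{0\}$ are continuous in $\theta$, and $T(\theta)=\frac12\sum_j(f(u_j)-f(v_j))\me^{2\mi(j-1)\theta}$ is a non-zero trigonometric polynomial.

The differences $d=m_{i+1}-m_i$ take finitely many values. Let $\Theta$ be an open set of almost full measure whose closure lies in $(0,\pi)$ and avoids the finitely many zeros of $T(\theta)$ and of the functions $\sin2d\theta$. By \eqref{eq:twoangles}, condition (b) of Lemma~\ref{lem:steer} holds for all $N\geqslant2$ and $\theta\in\Theta$, with a single constant $C$. We take $Q=\one$, and let $Y$ be the mean of the first term of $X_i$, which is a multiple of $J$.

The subshift $\X_\varrho$ has a unique invariant measure $\nu$. Hence the upper limit in condition (a) is at most a constant times $b_N(\theta)+o(1)$ as $N\to\infty$, uniformly on $\Theta$, where
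\[
b_N(\theta)\,=\,\int\Bigl|\frac1N\sum_{0\leqslant j<n_N}V_j\,\me^{2\mi j\theta}\Bigr|\dd\nu(y).
\]
The function $b_N$ is continuous, and $\int_0^\pi b_N^2\dd\theta=O(1/N)$ by Parseval's identity. So (a) holds on an open subset of $\Theta$ whose complement in $\Theta$ has measure $O(1/N)$. By Lemmas~\ref{lem:steer} and~\ref{lem:criterion}, the corresponding open set of energies lies in $\Sigma_\kappa$ for all small $\kappa\neq0$. Its measure is arbitrarily close to $4$ for suitable $\Theta$ and $N$.
\end{proof}

\section{The random Fibonacci Hamiltonian}\label{sec:fib}

From now on, we consider
\[
\vartheta\colon\ a\mapsto\begin{cases}ab,&\text{with probability }p,\\ ba,&\text{with probability }1-p,\end{cases}\qquad b\mapsto a,
\]
with $0<p<1$ and $f(a)\neq f(b)$. We write $A(w)$ for $A_E(f(w))$. All realisations of $\vartheta^n(a)$ have the same letter counts. Hence the letters have irrational frequencies in every element of $\X_\vartheta$, and there are no periodic points.

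\begin{prop}\label{prop:fibE}
For the random Fibonacci substitution, $\mc E=\varnothing$.
\end{prop}

\begin{proof}
Suppose $E\in\mc E$. All realisations of $\vartheta^3(a)$ have length five. By Lemma~\ref{lem:switch}, there is a probability measure $m$ on $\PP$ such that $A(u)m$ is the same for all of them. Indeed, the invariant family at the origin is a function of $x^-$, and at the site $5$ it is a function of $x^+$. The realisations include the three pairs
\[
ab\,aab,\ ba\,aab;\qquad a\,ab\,ab,\ a\,ba\,ab;\qquad ab\,ab\,a,\ ab\,ba\,a .
\]
Therefore, $G=A(ba)^{-1}A(ab)$ preserves each of the measures $m$, $A(a)m$ and $A(ab)m$.

Put $\alpha=E-f(a)$ and $\beta=E-f(b)$. A direct computation gives $\tr G=2+(\alpha-\beta)^2>2$, and shows that the two fixed points of $G$ are the roots of
\begin{equation}\label{eq:fix}
(\alpha-\xi)(\beta-\xi)\,=\,1 .
\end{equation}
Since $G$ is hyperbolic, its invariant measures are carried by these roots. For $\xi\in\supp m$, the points $\xi$, $A(a)\xi=\beta-\xi$ and $A(ab)\xi=1/\xi$ thus all satisfy \eqref{eq:fix}. For the second point, this says that $1/\xi=\alpha-\beta+\xi$. For the third, it then says that $(\beta-\xi)(2\beta-\alpha-\xi)=1$. Comparing with \eqref{eq:fix} gives $\alpha=\beta$, a contradiction.
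\end{proof}

We turn to the spectrum. Let $\X_{\mathrm F}\subset\X_\vartheta$ be the subshift of the deterministic Fibonacci substitution. A \emph{marking} of $y\in\X_{\mathrm F}$ is a sequence $s\in\{0,1\}^\Z$ such that $s_{i+1}\neq s_i$ precisely when $y_i=b$. We call the index $i$ \emph{free} if $(y_i,s_i)=(a,0)$. Given two words $c$ and $d$, we attach to the index $i$ the block
\begin{equation}\label{eq:blocks}
cd\ \text{ or }\ dc\quad\text{if $i$ is free},\qquad d\quad\text{if }(y_i,s_i)=(b,1),\qquad dc\quad\text{otherwise}.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $u$ and $v$ be realisations of $\vartheta^n(a)$ and $\vartheta^n(b)$, respectively. Let $(c,d)$ be either $(uu,v)$ or $(uvvu,u)$. For every marked $y\in\X_{\mathrm F}$ and all choices at the free indices, the concatenation of the blocks \eqref{eq:blocks} lies in $\X_\vartheta$.
\end{lemma}

\begin{proof}
Replace each $y_i$ by a realisation of $\vartheta^2(y_i)$, according to the value of $(y_i,s_i)$:
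\[
(a,0)\mapsto aab\text{ or }baa,\qquad(b,0)\mapsto ba,\qquad(a,1)\mapsto aba,\qquad(b,1)\mapsto ab .
\]
Whenever $s_i=1$, the $i$th word starts with $a$, and we regard this letter as the last letter of the preceding word. This gives the blocks \eqref{eq:blocks} for $(c,d)=(aa,b)$. Now substitute $u$ for $a$ and $v$ for $b$ to obtain the first case. For the second, substitute $uv$ and $vu$ for the two letters of each pair $aa$, and $u$ for $b$. These words are realisations of $\vartheta^{n+1}(a)$ and $\vartheta^{n+1}(b)$, respectively.
\end{proof}

The next lemma produces energies that resemble the critical energies of the dimer model. Its proof uses the Fibonacci trace map; compare \cite{Suto}.

\begin{lemma}\label{lem:critical}
Let $U$ be a bounded open interval that meets $\Sigma$. There are an energy $E_0\in U$, a pair $(c,d)$ as in Lemma~\ref{lem:blocks} with $|d|\geqslant2$, and a word $z$ with $c=zz$ or $c=dzzd$, such that at $E_0$
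\[
\tr A(z)=0,\qquad0<|\tr A(d)|<2,\qquad A(z)A(d)\neq A(d)A(z).
\]
\end{lemma}

\begin{proof}
Choose $E_*\in\Sigma$ and $\eta>0$ with $(E_*-\eta,E_*+\eta)\subset U$. There are $x\in\X_\vartheta$ and a finitely supported vector $\varphi$ with $\|(H_{f(x)}-E_*)\varphi\|<\eta\|\varphi\|$. Take a subword of $x$ that covers the support of $\varphi$ and one more site on either side. For a suitable $n$, it is contained in a realisation $w^1$ of $\vartheta^n(a)$. Let $w^0$ be a realisation of $\vartheta^n(b)$, and define $w^{k+1}=w^kw^{k-1}$, where superscripts are indices. Then $w^k$ and $w^{k-1}$ are realisations of $\vartheta^{n+k-1}(a)$ and $\vartheta^{n+k-1}(b)$. The traces $t_k=\tr A(w^k)$ satisfy
\begin{equation}\label{eq:trace}
t_{k+1}\,=\,t_kt_{k-1}-t_{k-2}\qquad(k\geqslant2).
\end{equation}

\emph{The number of zeros of $t_k$ in $U$ tends to infinity.} Consider the periodic potential with period $f(w^k)$ and the boundary condition $\psi(j+|w^k|)=\mi\psi(j)$. This defines a Hermitian matrix. Its eigenvalues are the zeros of $t_k$, and they are simple because $A(w^k)$ then has the distinct eigenvalues $\pm\mi$. Each of the disjoint copies of $w^1$ in $w^k$ carries a copy of $\varphi$. These vectors have disjoint supports, and so do their images under the matrix. By the min-max principle, there are at least as many eigenvalues in $U$ as there are copies of $w^1$.

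\emph{For large $k$, every zero of $t_k$ in $U$ satisfies $|t_{k-1}|<2$ or $|t_{k+1}|<2$.} Put $h_i=|t_{k-i}|$ at such a zero. As $t_{k+1}=-t_{k-2}$, a failure of the claim means that $h_0=0$ and $h_1,h_2\geqslant2$. By \eqref{eq:trace}, we have $h_{i+1}\geqslant h_ih_{i-1}-h_{i-2}$. Induction gives $h_i\geqslant2+\max\{h_{i-1},h_{i-2}\}$ for $3\leqslant i\leqslant k$. Thus $|t_0|=h_k\geqslant2(k-1)$, which is impossible for large $k$ because $t_0$ is bounded on $U$.

\emph{Only finitely many energies have to be avoided.} Suppose that two among three consecutive traces vanish. By \eqref{eq:trace}, the same holds for the preceding triple, and hence eventually $t_0t_1=0$. This happens for finitely many energies. Next, $A(w^k)$ and $A(w^{k+1})$ generate the same group for all $k$, so they commute precisely when $A(w^0w^1)=A(w^1w^0)$. The letter counts of $w^0$ and $w^1$ are linearly independent, so $w^0w^1\neq w^1w^0$. After cancelling the common suffix of these words, \eqref{eq:asymp} shows that their transfer matrices differ for large $E$. They therefore agree for only finitely many energies.

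For large $k$, we can thus choose a zero $E_0\in U$ of $t_k$ outside these two finite sets. Put $z=w^k$. If $|t_{k-1}|<2$, take $d=w^{k-1}$ and $c=zz$. Otherwise, take $d=w^{k+1}$ and $c=dzzd$.
\end{proof}

\begin{prop}\label{prop:interior}
The energy $E_0$ from Lemma~\ref{lem:critical} is an interior point of $\Sigma$.
\end{prop}

\begin{proof}
After a fixed conjugation in $\SL$, we may assume that $O_d=A_{E_0}(d)$ is a rotation. Its angle is not in $\frac\pi2\Z$. Since $A_{E_0}(zz)=-\one$, the blocks $cd$ and $dc$ have the same transfer matrix $O_*$ at $E_0$, which is a rotation as well. By \eqref{eq:first},
\[
A_{E_0+\eps}(w)\,=\,A_{E_0}(w)\bigl(\one+\eps JQ(w)+O(\eps^2)\bigr),
\]
where $Q(w)=\sum_jr_jr_j^{\intercal}$ is positive definite for $|w|\geqslant2$. These matrices satisfy
\[
Q(ww')\,=\,Q(w)+A_{E_0}(w)^{\intercal}Q(w')A_{E_0}(w).
\]

We claim that $\Delta=\frac12(Q(cd)-Q(dc))$ is traceless and non-zero. If $c=zz$, then
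\[
2\Delta\,=\,Q(zz)-O_d^{\intercal}Q(zz)O_d ,
\]
and if $c=dzzd$, then $2\Delta$ is this matrix conjugated by $O_d$. So $\Delta$ is traceless. Let $t'$ be the derivative of $\tr A(z)$ at $E_0$. Differentiating the identity $A(zz)=(\tr A(z))A(z)-\one$ gives $JQ(zz)=-t'A_{E_0}(z)$, and in particular $t'\neq0$. If $\Delta$ were zero, $O_d$ would commute with $JQ(zz)$ and hence with $A_{E_0}(z)$. This is excluded by Lemma~\ref{lem:critical}.

For a marked $y\in\X_{\mathrm F}$ and a rotation $O_0$, let $O_{i+1}$ be the product of $O_i$ and the transfer matrix at $E_0$ of the $i$th block. It does not depend on the choices at the free indices. The map $(y,s_0,O_0)\mapsto(Sy,s_1,O_1)$ is a homeomorphism of $\X_{\mathrm F}\times\{0,1\}\times\mathrm{SO}(2)$. Fix an ergodic measure for it and a generic point $(y,s_0,O_0)$. Let $Q_i$ be the mean of $O_i^{\intercal}Q(w)O_i$ over the one or two blocks $w$ allowed at the index $i$. This is a continuous, positive definite function evaluated along the orbit. Its integral $Q$ is positive definite as well.

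Let $E=E_0+\eps$, and let $p_i$ be the solution vector at the start of the $i$th block, multiplied by $O_i^{-1}$. Then $p_{i+1}=(\one+\eps(X_i\pm D_i)+O(\eps^2))p_i$, with
\[
X_i=JQ_i,\qquad D_i=\begin{cases}O_i^{\intercal}J\Delta\,O_i,&\text{if $i$ is free},\\0,&\text{otherwise}.\end{cases}
\]
The matrix $J\Delta$ is symmetric, traceless and non-zero. We check the assumptions of Lemma~\ref{lem:steer} with $Y=JQ$. We have $\langle Qp,JQp\rangle=0$. By genericity and the mean ergodic theorem, the upper limit in (a) tends to zero as $N\to\infty$.

For (b), let $i<i'$ be successive free indices. There are two cases. Either $i'=i+1$, and then $O_{i'}O_i^{-1}=O_*$. Or the word between them is $bab$ or $baab$, and then $O_{i'}O_i^{-1}=O_*^jO_d$ with $j\in\{3,4\}$. The first case occurs with bounded gaps, because $aabaa$ occurs in $y$ with bounded gaps and one of its two factors $aa$ is marked by $0$. The second case occurs with bounded gaps too, since every second $b$ is marked by $0$. If the angle of $O_*$ lies in $\frac\pi2\Z$, the angles of $O_*^jO_d$ do not. In any event, \eqref{eq:twoangles} yields (b) for all large $N$, with a constant that is independent of $N$.

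By Lemma~\ref{lem:steer}, for all small $\eps\neq0$ and every initial vector, we can choose the blocks at the free indices $i\geqslant0$ so that the solution decays. Lemmas~\ref{lem:blocks} and~\ref{lem:criterion} give $E_0+\eps\in\Sigma$. As $\Sigma$ is closed, it contains a neighbourhood of $E_0$.
\end{proof}

\begin{theorem}\label{thm:fib}
Consider the random Fibonacci substitution with $0<p<1$ and $f(a)\neq f(b)$. The Lyapunov exponent is positive and continuous on $\R$. Almost surely, $H_x$ has pure point spectrum with exponentially decaying eigenfunctions, and the bound in Theorem~\ref{thm:main}\textup{(b)} holds with $I=\Sigma$. The spectrum $\Sigma$ is the closure of its interior.
\end{theorem}

\begin{proof}
The words $ab$ and $ba$ form a switch. The statements on the exponent and on localisation therefore follow from Lemma~\ref{lem:switch}, Theorem~\ref{thm:main} and Proposition~\ref{prop:fibE}. By Lemma~\ref{lem:critical} and Proposition~\ref{prop:interior}, every open interval that meets $\Sigma$ contains an interior point of $\Sigma$.
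\end{proof}

\begin{remark}
For $p\in\{0,1\}$, one recovers the Fibonacci Hamiltonian, whose spectrum is singular continuous and is a Cantor set of measure zero \cite{Suto}. Both properties are thus lost under arbitrarily rare flips in the substitution rule. We do not know whether $\Sigma$ has finitely many gaps, nor whether every primitive random substitution potential of positive entropy has an interval in its spectrum at large coupling.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADZ1} A.~Avila, D.~Damanik and Z.~Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent, \emph{Invent. Math.} \textbf{231} (2023), 851--927.

\bibitem{ADZ2} A.~Avila, D.~Damanik and Z.~Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization, arXiv:2402.00215.

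\bibitem{AV} A.~Avila and M.~Viana, Extremal Lyapunov exponents: an invariance principle and applications, \emph{Invent. Math.} \textbf{181} (2010), 115--178.

\bibitem{BSS} M.~Baake, T.~Spindeler and N.~Strungaru, Diffraction of compatible random substitutions in one dimension, \emph{Indag. Math.} \textbf{29} (2018), 1031--1071.

\bibitem{Breiman} L.~Breiman, The strong law of large numbers for a class of Markov chains, \emph{Ann. Math. Statist.} \textbf{31} (1960), 801--803.

\bibitem{CKM} R.~Carmona, A.~Klein and F.~Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Commun. Math. Phys.} \textbf{108} (1987), 41--66.

\bibitem{CS} W.~Craig and B.~Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math. J.} \textbf{50} (1983), 551--560.

\bibitem{DF} D.~Damanik and J.~Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Amer. Math. Soc., Providence, RI (2022).

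\bibitem{DG} D.~Damanik and A.~Gorodetski, Must the spectrum of a random Schr\"odinger operator contain an interval?, \emph{Commun. Math. Phys.} \textbf{393} (2022), 1583--1613.

\bibitem{DGK} D.~Damanik, A.~Gorodetski and V.~Kleptsyn, Localization for random Schr\"odinger operators defined by block factors, arXiv:2504.08153.

\bibitem{DSS} D.~Damanik, R.~Sims and G.~Stolz, Localization for discrete one-dimensional random word models, \emph{J. Funct. Anal.} \textbf{208} (2004), 423--445.

\bibitem{FK} H.~Furstenberg and Y.~Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} \textbf{46} (1983), 12--32.

\bibitem{GL} C.~Godr\`eche and J.~M.~Luck, Quasiperiodicity and randomness in tilings of the plane, \emph{J. Stat. Phys.} \textbf{55} (1989), 1--28.

\bibitem{GMRS} P.~Gohlke, A.~Mitchell, D.~Rust and T.~Samuel, Measure theoretic entropy of random substitution subshifts, \emph{Ann. Henri Poincar\'e} \textbf{24} (2023), 277--323.

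\bibitem{GS} P.~Gohlke and T.~Spindeler, Ergodic frequency measures for random substitutions, \emph{Studia Math.} \textbf{255} (2020), 265--301; arXiv:1810.11122.

\bibitem{GK} A.~Gorodetski and V.~Kleptsyn, Non-stationary Anderson localization, \emph{Commun. Amer. Math. Soc.} \textbf{5} (2025); arXiv:2403.15970.

\bibitem{JSS} S.~Jitomirskaya, H.~Schulz-Baldes and G.~Stolz, Delocalization in random polymer models, \emph{Commun. Math. Phys.} \textbf{233} (2003), 27--48.

\bibitem{JZ} S.~Jitomirskaya and X.~Zhu, Large deviations of the Lyapunov exponent and localization for the 1D Anderson model, \emph{Commun. Math. Phys.} \textbf{370} (2019), 311--324.

\bibitem{Kotani} S.~Kotani, Jacobi matrices with random potentials taking finitely many values, \emph{Rev. Math. Phys.} \textbf{1} (1989), 129--133.

\bibitem{Led} F.~Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, Berlin (1986), 56--73.

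\bibitem{Lenz} D.~Lenz, Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals, \emph{Commun. Math. Phys.} \textbf{227} (2002), 119--130.

\bibitem{OW} D.~S.~Ornstein and B.~Weiss, Every transformation is bilaterally deterministic, \emph{Israel J. Math.} \textbf{21} (1975), 154--158.

\bibitem{RS} D.~Rust and T.~Spindeler, Dynamical systems arising from random substitutions, \emph{Indag. Math.} \textbf{29} (2018), 1131--1155.

\bibitem{Markov} \emph{Spectral theory of one-dimensional Schr\"odinger operators with Markov, hidden Markov, and unbounded i.i.d.\ potentials}, preprint (2026), arXiv:2612.35773.

\bibitem{Suto} A.~S\"ut\H{o}, Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian, \emph{J. Stat. Phys.} \textbf{56} (1989), 525--531.

\bibitem{VP} M.~T.~Velhinho and I.~R.~Pimentel, Lyapunov exponent for pure and random Fibonacci chains, arXiv:cond-mat/0001060.

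\bibitem{Viana} M.~Viana, \emph{Lectures on Lyapunov Exponents}, Cambridge University Press, Cambridge (2014).

\end{thebibliography}

\end{document}
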